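\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\con}{\mathfrak{m}}
\newcommand{\bD}{\overline{D}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Robustly transitive diffeomorphisms without periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every torus of dimension at least four we construct a real-analytic, volume preserving diffeomorphism that is $C^1$-robustly transitive and has no periodic point. The example is robustly topologically mixing, commutes with a free circle action, and has no hyperbolic invariant measure. The same mechanism applies to typical circle extensions of a large class of non-Anosov systems. It also gives flows all of whose non-trivial time-$t$ maps are $C^1$-robustly transitive.
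\end{abstract}

\section{Introduction and Main Theorem}

Let $f$ be a diffeomorphism of a closed connected manifold $M$. It is \emph{transitive} if, given non-empty open sets $U$ and $V$, the set $f^n(U)$ meets $V$ for some $n\geq 0$. It is \emph{(topologically) mixing} if this happens for all large $n$. We call $f$ \emph{robustly} transitive, or robustly mixing, when every diffeomorphism in a $C^1$ neighborhood of $f$ has the property. The perturbations are arbitrary: they need not preserve a volume, a fibration or a symmetry.

Robust transitivity has strong consequences. On surfaces it implies that $f$ is Anosov \cite{Ma82}, and in any dimension it forces a dominated splitting \cite{DPU,BDP}. It is also closely tied to periodic orbits. For a generic robustly transitive diffeomorphism the whole manifold is a homoclinic class \cite{BC}, and far from tangencies this holds on an open and dense set \cite{ACS}. Carrasco and Obata \cite{CO} asked whether it holds for all $C^1$ perturbations of their example. Behind such questions lies a more basic one:
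\begin{center}
\emph{Does every robustly transitive diffeomorphism have a periodic point?}
\end{center}
The problem was pointed out by Bonatti and Guelman \cite{BG}, and it is Question~1 in \cite{TZ}. The known constructions bear on it as follows.

\begin{itemize}
\item[-] \emph{Anosov maps and their deformations} \cite{Sh,Ma78,BV} keep a large hyperbolic part, and with it infinitely many periodic orbits.

\item[-] \emph{Blenders} \cite{BD} are hyperbolic sets, so here periodic orbits belong to the mechanism itself. This includes the examples of Cheng, Gan and Shi \cite{CGS}, which show that robust transitivity does not imply mixing.

\item[-] \emph{Hyperbolicity along selected orbits.} The property SH of Pujals and Sambarino \cite{PS} asks for an orbit with expanding center in each strong unstable disc. It is one of the main tools in the work of Crovisier and Potrie \cite{CP} on one-dimensional centers. The proof in \cite{CO} selects orbits with a center of saddle type, and Pi\~neyr\'ua \cite{Pi} defined a general property of this kind. In \cite{PS,CO} the selected orbits accumulate on hyperbolic sets.

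\item[-] \emph{Isometric center.} Circle extensions of Anosov maps and time-one maps of Anosov flows often have no periodic point, so they are the natural candidates. However, Shi \cite{Shi} showed that partially hyperbolic automorphisms of Heisenberg nilmanifolds are $C^1$ limits of Axiom~A maps with attractors. Tsujii and Zhang \cite{TZ} recently proved, by spectral methods, that the time-one map of a generic conservative Anosov flow in dimension three stays transitive under perturbations that are small in the $C^s$ topology, for a large integer $s$. This answers the question in that topology.
\end{itemize}

In the $C^1$ topology the question has, to our knowledge, remained open. We show that the answer is negative, by an explicit example.

Let $\T=\R/\Z$, let $d\geq 4$ and $k=d-2$, and fix a hyperbolic matrix $A\in \mathrm{SL}(k,\Z)$. Write $(w,t,\theta)$ for the points of $\T^d=\T^k\times\T\times\T$, and $e_1$ for the first basis vector of $\R^k$. For parameters $\varepsilon,c,\alpha$, set
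\begin{equation}\label{eq.F}
F(w,t,\theta)=\big(A(w+\varepsilon s\,e_1),\ t+\varepsilon s+c,\ \theta+t+\alpha\big),
\qquad s=\sin 2\pi(t-w_1).
\end{equation}
This is a real-analytic diffeomorphism that preserves Lebesgue measure.

\begin{maintheorem}
Replace $A$ by a sufficiently high power and let $\varepsilon>0$ be sufficiently small. Then $F$ is $C^1$-robustly mixing whenever $|c|<\varepsilon/2$. For almost every such $c$, and for all but countably many $\alpha$, the map $F$ has no periodic point.
\end{maintheorem}

\begin{remark}
The vector field $\partial_\theta$ is $F$-invariant, so every invariant measure has a zero Lyapunov exponent. Thus $F$ has no hyperbolic set, and in particular no blender and no homoclinic class. Suspending the aperiodic maps $F$ gives $C^1$-robustly transitive flows without closed orbits in every dimension at least five.
\end{remark}

The phenomenon is not special to the formula \eqref{eq.F}. For a closed manifold $N$, let $\cS(N)$ be the set of partially hyperbolic diffeomorphisms $g$ such that both strong foliations are minimal, and both $g$ and $g^{-1}$ have the property SH (see Section~\ref{s.prelim}). This class is large. By \cite[Theorem~C and the remark after it]{CP}, the partially hyperbolic diffeomorphisms with one-dimensional center contain a $C^1$-open and dense set in which every transitive non-Anosov map belongs to $\cS(N)$. Our proofs do not use this fact.

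\begin{theoremA}
Let $g\in\cS(N)$ be of class $C^\infty$.
\begin{enumerate}
\item For an open and dense set of $\varphi\in C^\infty(N,\T)$, the circle extension $g_\varphi(x,\theta)=(g(x),\theta+\varphi(x))$ is $C^1$-robustly mixing.
\item For an open and dense set of smooth roof functions $\tau>0$, every time-$t$ map $X^t$, $t\neq0$, of the suspension flow of $g$ is $C^1$-robustly mixing.
\end{enumerate}
If $g$ has only countably many periodic points, then $g_\varphi$ has none for a residual set of $\varphi$, and $X^t$ has none for all but countably many $t$.
\end{theoremA}

Applied to the map of $\T^3$ underlying \eqref{eq.F}, part 2 gives a conservative flow on a closed $4$-manifold whose non-trivial time-$t$ maps are all robustly mixing. So there are also examples without periodic points that are isotopic to the identity. Larger symmetry groups occur too.

\begin{theoremB}
Let $\Gamma$ be a compact connected Lie group of dimension $n\geq1$. There is a smooth, volume preserving, $C^1$-robustly mixing diffeomorphism of $\T^{3n}\times\Gamma$ that commutes with a free action of $\Gamma$ and has no periodic point. Each of its invariant measures has at least $n$ zero Lyapunov exponents.
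\end{theoremB}

The outline of the proof comes from \cite{PS} and \cite{CO}; see also \cite{Pi}. Along a strong unstable disc one selects a good future, and uses it to grow a large disc in the forward iterates of any open set. One does the same for the past, and then shows that the two discs cross.

The new point is a dimension count. The map $F$ is a circle extension of a map $g$ whose center direction is expanded along some orbits and contracted along others. Therefore the forward discs and the backward discs can \emph{both} contain this direction. Their projections to the base meet along a curve, where a point would be enough for transitivity. We spend the spare dimension on the circle: the heights of the two discs vary differently along the curve, so the discs cross. The $\theta$ direction never has to be expanded or contracted, and no orbit has to close up.

Two questions are left open. We do not know whether dimension three admits a $C^1$-robustly transitive diffeomorphism without periodic points. Nor do we decide the question of \cite{CO} for their particular map; the Main Theorem shows that a positive answer cannot follow from robust mixing alone.

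\section{Preliminaries}\label{s.prelim}

We first recall some facts on partial hyperbolicity in the presence of a symmetry group. We then study the base of the example. The conorm of an invertible linear map $L$ is denoted by $\con(L)=\|L^{-1}\|^{-1}$.

\subsection{Partial hyperbolicity and symmetries}\label{ss.sym}

A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ into non-trivial bundles and an integer $\ell\geq1$ such that, at every point,
\[
\|Df^\ell|_{E^{ss}}\|<\min\{1,\con(Df^\ell|_{E^c})\},\qquad
\max\{1,\|Df^\ell|_{E^c}\|\}<\con(Df^\ell|_{E^{uu}}).
\]
This is a $C^1$-open condition. The bundles $E^{ss}$ and $E^{uu}$ are tangent to invariant foliations with leaves $W^{ss}(x)$ and $W^{uu}(x)$. We write $W^{uu}(x;R)$ for the closed intrinsic ball of radius $R$. Discs of bounded radius in these leaves depend continuously on $x$ and on $f$, in the $C^1$ topology \cite{HPS}. A foliation is \emph{minimal} if all its leaves are dense.

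Suppose that $f$ commutes with a smooth locally free action of a connected Lie group $\Gamma$, and let $\cO$ be the bundle tangent to the orbits. The derivative $Df$ preserves each infinitesimal generator of the action. Hence $Df|_{\cO}$ is an isometry for a suitable norm, and $\cO\subset E^c$. We denote by $\bD f$ the map induced on $E^c/\cO$, and we put
\[
Z=E^{ss}\oplus\cO .
\]
The group preserves the strong foliations. Moving $W^{ss}(x;\delta)$ by a small neighborhood of the identity in $\Gamma$ therefore gives a $C^1$ disc $\Pi(x)$ tangent to $Z$, which depends continuously on $x$. We call it the \emph{plaque} of $x$. For a $\Gamma$-orbit $P$ we set
\[
W^s(P)=\bigcup_{a\in P}W^{ss}(a),\qquad W^u(P)=\bigcup_{a\in P}W^{uu}(a).
\]
Note that $W^s(P)$ contains the plaque of each of its points.

\begin{definition}\label{def.SH}
The map $f$ has the \emph{property SH modulo $\Gamma$} if there are $R,C,\kappa>0$ such that every disc $W^{uu}(x;R)$ contains a point $y$ with
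\[
\con\big(\bD f^n(f^jy)\big)\geq C^{-1}e^{\kappa n}\qquad\text{for all } j,n\geq0 .
\]
\end{definition}

For the trivial group this is the property SH of \cite{PS}.

Let $W^+(x)$ be the set of points $y$ such that $d(f^{-n}y,f^{-n}x)\to0$ exponentially fast as $n\to+\infty$. Define $W^-(x)$ in the same way with forward iterates. These sets do not change when $f$ is replaced by a positive iterate.

Suppose that $\bD f$ is uniformly expanding over a compact invariant set $\Lambda$. Over $\Lambda$, the forward iterates of $Df|_Z$ are bounded and $Df$ expands $TM/Z$. So $Z$ has a uniformly expanded invariant complement there, and the strong unstable manifold theorem applies with any rate slightly larger than $1$; see \cite[\S5]{HPS} or \cite[Theorem~6.2.8]{KH}. It says that, for $x\in\Lambda$, the set $W^+(x)$ is an injectively immersed $C^1$ manifold whose tangent space at $x$ is a complement of $Z_x$. Its local pieces depend continuously on $x$ in the $C^1$ topology. The analogous statement holds for $W^-(x)$ where $\bD f$ is uniformly contracting.

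\subsection{Extensions}\label{ss.ext}

\begin{lemma}\label{l.pq}
Every $g\in\cS(N)$ has hyperbolic periodic points $p$ and $q$ such that $E^c$ is expanded at $p$ and contracted at $q$. For any such pair, $W^s(p)$ and $W^u(q)$ are dense. Moreover $\cJ=W^u(p)\cap W^s(q)$ is a non-empty transverse intersection, tangent to $E^c$.
\end{lemma}

\begin{proof}
The $\omega$-limit set of a point $y$ as in Definition~\ref{def.SH} is a hyperbolic set with expanding center. The shadowing lemma gives $p$, and $q$ is found using $g^{-1}$. The manifolds $W^s(p)=W^{ss}(p)$ and $W^u(q)=W^{uu}(q)$ are dense by minimality. The manifolds $W^u(p)$ and $W^s(q)$ are tangent to $E^c\oplus E^{uu}$ and $E^{ss}\oplus E^c$ respectively. They meet because $W^u(p)$ contains the dense leaf $W^{uu}(p)$.
\end{proof}

Let $g\in\cS(N)$ be smooth, let $\Gamma$ be a compact connected Lie group, and let $\varphi:N\to\Gamma$ be smooth. The extension
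\[
g_\varphi(x,\gamma)=(g(x),\varphi(x)\gamma)
\]
commutes with right translations. It is partially hyperbolic, its center bundle is the preimage of that of $g$, and its strong leaves are graphs of bounded slope over the strong leaves of $g$ \cite{BP}. Since $\bD g_\varphi=Dg|_{E^c}$, both $g_\varphi$ and its inverse have the property SH modulo $\Gamma$.

Put $P=\{p\}\times\Gamma$ and $Q=\{q\}\times\Gamma$. Then $W^s(P)=W^s(p)\times\Gamma$ and $W^u(Q)=W^u(q)\times\Gamma$ are dense. The manifolds $W^+(p,\gamma)$ and $W^-(q,\gamma')$ are $C^1$ graphs over $W^u(p)$ and $W^s(q)$.

For $\Gamma=\T$ these graphs are given by the usual series. The manifolds $W^+(p,\theta)$ and $W^-(q,\theta')$ are the graphs of $\theta+\psi^+$ and $\theta'+\psi^-$, where
\[
\psi^+(z)=\sum_{j\geq1}\big[\varphi(g^{-j}z)-\varphi(g^{-j}p)\big],\qquad
\psi^-(z)=-\sum_{j\geq0}\big[\varphi(g^{j}z)-\varphi(g^{j}q)\big].
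\]
On $\cJ$ define $\Delta=\psi^+-\psi^-$. Its derivative is
\begin{equation}\label{eq.dDelta}
d\Delta(v)=\sum_{j\in\Z}d\varphi(Dg^jv),\qquad v\in T\cJ .
\end{equation}
Call $z\in\cJ$ \emph{regular} if $d\Delta(z)\neq0$. The projections of the two graphs are transverse along $\cJ$. Therefore
\begin{equation}\label{eq.transv}
\begin{gathered}
W^+(p,\theta)\text{ and }W^-(q,\theta')\text{ meet transversally over }z\in\cJ\\
\text{if and only if $z$ is regular and }\Delta(z)=\theta'-\theta .
\end{gathered}
\end{equation}
Let $m$ be a common period of $p$ and $q$, and write $S_m\varphi=\sum_{j=0}^{m-1}\varphi\circ g^j$. The series give
\begin{equation}\label{eq.shift}
\Delta(g^mz)=\Delta(z)+S_m\varphi(q)-S_m\varphi(p).
\end{equation}
The same formulas hold for extensions by $\R$.

\subsection{Estimates for the example}\label{ss.example}

Let $N=\T^k\times\T$ with the flat metric, and put $\xi(w,t)=t-w_1$. The map $F$ is the extension $g_\varphi$, with $\varphi(w,t)=t+\alpha$, of
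\[
g=L_c\circ H_\varepsilon,\qquad L_c(w,t)=(Aw,t+c),\qquad H_\varepsilon(w,t)=(w+\varepsilon s\,e_1,\ t+\varepsilon s).
\]
Here $s=\sin2\pi\xi$. The shear $H_\varepsilon$ preserves $\xi$ and the volume, and its inverse is $H_{-\varepsilon}$. Conservative shears of this kind were used in \cite{SW}. We always assume that $|c|<\varepsilon/2$, and we choose $\varepsilon$ after all other constants.

The inverse $g^{-1}$ is conjugate by $L_c$ to $L_c^{-1}\circ H_{-\varepsilon}$. Conjugating further by $t\mapsto t+\frac12$ changes $-\varepsilon$ into $\varepsilon$. So $g^{-1}$ is affinely conjugate to the map of the same family with data $(A^{-1},\varepsilon,-c)$. We choose the constants to suit both $A$ and $A^{-1}$. Then each statement proved for $g$ has a counterpart for $g^{-1}$.

Let $E^s_A$ and $E^u_A$ be the stable and unstable spaces of $A$. For small $\varepsilon$ the map $g$ is partially hyperbolic, and its bundles are $O(\varepsilon)$-close to $E^s_A$, $\R\partial_t$ and $E^u_A$. It has an invariant foliation tangent to $E^c\oplus E^{uu}$, and an invariant circle $\mathcal C$ that is tangent to $E^c$ and $C^1$-close to $\{0\}\times\T$ \cite[\S\S4 and 7]{HPS}.

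We orient and measure $E^c$ by the form $dt$. For $v\in E^c$ we have
\[
dt(Dg\,v)=dt(v)+2\pi\varepsilon\cos(2\pi\xi)\,d\xi(v),\qquad d\xi(v)=(1+O(\varepsilon))\,dt(v).
\]
Hence the center derivative of $g$ is
\begin{equation}\label{eq.center}
\lambda^c=1+2\pi\varepsilon\cos2\pi\xi+O(\varepsilon^2).
\end{equation}
It is positive everywhere, and $\lambda^c\geq1+\varepsilon$ where $|\xi|\leq 1/6$.

\begin{lemma}\label{l.steer}
After replacing $A$ by a power, there is $R>0$ such that the following holds for all small $\varepsilon$. For every $x\in N$ and $\xi_0\in\T$, the disc $W^{uu}(x;R)$ contains a point $y$ with $|\xi(g^jy)-\xi_0|\leq1/50$ for all $j\geq0$.
\end{lemma}

\begin{proof}
The form $dw_1$ does not vanish on $E^u_A$. Otherwise the non-zero integer covectors $dw_1\circ A^n$ would tend to zero. Choose $R$ so that $dw_1$ takes all values in $[-1,1]$ on the ball of radius $R-2$ in $E^u_A$. This choice is unaffected by taking powers of $A$. Take a power that expands $E^u_A$ by a factor at least $200R$.

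For small $\varepsilon$, every disc $W^{uu}(x;R-1)$ contains a point $x'$ with $\xi(x')=\xi_0$. On $W^{uu}(x';1/100)$ we have $|\xi-\xi_0|\leq1/50$, and the image of this disc contains $W^{uu}(gx';R)$. Repeating the construction gives a nested sequence of compact subsets of $W^{uu}(x;R)$. Take $y$ in their intersection.
\end{proof}

\begin{proposition}\label{p.base}
For small $\varepsilon$, the map $g$ belongs to $\cS(N)$.
\end{proposition}

\begin{proof}
The property SH follows from \eqref{eq.center} and Lemma~\ref{l.steer} with $\xi_0=0$. By symmetry it also holds for $g^{-1}$.

We next show that, given $\delta>0$, every strong leaf is $\delta$-dense once $\varepsilon$ is small. Apply Lemma~\ref{l.steer} twice in the same disc, with $\xi_0=1/4$ and $\xi_0=-1/4$, and lift to $\T^k\times\R$. At each step the coordinate $t$ changes by at least $c+\varepsilon/2$ along the first orbit, and by at most $c-\varepsilon/2$ along the second. After a number $n$ of steps independent of $x$, the two values of $t$ differ by more than $1$. So $t$ takes every value in $\T$ on the leaf $g^n(W^{uu}(x))$, and every strong unstable leaf has this form.

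Choose $R_\delta$ such that the ball of radius $R_\delta$ in $E^u_A$ is $\delta/2$-dense in $\T^k$. For small $\varepsilon$, each disc $W^{uu}(z;R_\delta+1)$ is close to a flat one, so it passes within $\delta$ of every point of $\T^k\times\{t(z)\}$. Hence every strong unstable leaf is $\delta$-dense. By symmetry the same holds for strong stable leaves.

Now let $V$ be a non-empty open set. Some forward iterate of $V$ contains a strong unstable disc of radius $R$. It therefore contains a point $y$ with $|\xi(g^jy)|\leq1/50$ for all $j\geq0$. Give $E^c\oplus E^{uu}$ the metric that makes the sum orthogonal, equals $|dt|$ on $E^c$, and is the flat metric on $E^{uu}$. It is $O(\varepsilon)$-close to the flat metric. On the center-unstable disc of radius $1/20$ about $g^jy$ we have $|\xi|<1/6$, so $Dg$ expands this metric by at least $1+\varepsilon$. Consequently $g^n(V)$ contains a center-unstable disc of radius $1/20$ for all large $n$.

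These discs are $C^1$-close to flat discs parallel to $E^u_A\oplus\R\partial_t$. Thus there is $\delta>0$, independent of $\varepsilon$, such that each of them meets every $\delta$-dense strong stable leaf. So every strong stable leaf meets $g^n(V)$, and by invariance every strong stable leaf meets $V$. This proves that the strong stable foliation is minimal. The strong unstable one is minimal by symmetry.
\end{proof}

\begin{lemma}\label{l.arc}
The map $g$ has fixed points $p,q$ with $\lambda^c(p)>1>\lambda^c(q)$, and there is an open arc $J\subset W^u(p)\cap W^s(q)$, tangent to $E^c$, with $g(J)=J$.
\end{lemma}

\begin{proof}
Both $t$ and $\xi$ are global coordinates on the circle $\mathcal C$, and $g$ changes $t$ by $\varepsilon\sin2\pi\xi+c$. The fixed points on $\mathcal C$ are therefore the two solutions of $\sin2\pi\xi=-c/\varepsilon$. At one of them $\cos2\pi\xi>1/2$, and at the other $\cos2\pi\xi<-1/2$. By \eqref{eq.center}, they are a repeller $p$ and an attractor $q$ for $g|_{\mathcal C}$. Let $J$ be a component of $\mathcal C\setminus\{p,q\}$.
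\end{proof}

\begin{lemma}\label{l.countable}
For fixed $\varepsilon$ and almost every $c$, the map $g=g_c$ has only countably many periodic points.
\end{lemma}

\begin{proof}
Fix $n\geq1$ and consider $\Phi(x,c)=g_c^n(x)-x\in\T^{k+1}$. At a zero of $\Phi$, the image of $\partial_x\Phi=Dg^n-I$ contains $E^{ss}\oplus E^{uu}$. Moreover
\[
\partial_c\Phi=\sum_{j=1}^nDg^{n-j}(g^jx)\,\partial_t .
\]
The center component of $\partial_t$ is positive at every point, and $\lambda^c>0$. So $\partial_c\Phi$ has a positive center component, and $0$ is a regular value of $\Phi$. By Sard's theorem, $0$ is a regular value of $\Phi(\cdot,c)$ for almost every $c$. For these $c$ the map $g_c^n$ has finitely many fixed points.
\end{proof}

\section{Robust mixing: proof of the Main Theorem}\label{s.mixing}

We use the notation of Section~\ref{ss.sym}. All three theorems rest on the following criterion. Its hypotheses concern only $f$; the perturbations are not required to keep any of this structure.

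\begin{theorem}\label{t.criterion}
Let $f$ be a partially hyperbolic diffeomorphism that commutes with a smooth locally free action of a connected Lie group $\Gamma$. Assume the following.
\begin{enumerate}
\item[(H1)] Both $f$ and $f^{-1}$ have the property SH modulo $\Gamma$.
\item[(H2)] There are compact $\Gamma$-orbits $P$ and $Q$, invariant under an iterate of $f$, such that $\bD f$ is uniformly expanding along the orbit of $P$ and uniformly contracting along the orbit of $Q$. The sets $W^s(P)$ and $W^u(Q)$ are dense.
\item[(H3)] For all $a\in P$ and $b\in Q$, the manifolds $W^+(a)$ and $W^-(b)$ have a point of transverse intersection.
\end{enumerate}
Then $f$ is $C^1$-robustly mixing.
\end{theorem}

The first lemma is the openness argument of \cite{PS}, applied to $E^c/\cO$. For $m\geq1$ put
\[
G_m=\{x\in M:\ \con(\bD f^m(x))>2\}.
\]

\begin{lemma}\label{l.good}
For every large $m$ there is a $C^1$ neighborhood $\mathcal U$ of $f^m$ with the following property. If $h\in\mathcal U$ and $U$ is a non-empty open set, then some forward $h$-iterate of $U$ contains a point whose whole forward $h$-orbit lies in $G_m$.
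\end{lemma}

\begin{proof}
Let $R,C,\kappa$ be as in Definition~\ref{def.SH}, and fix $\ell$ with $C^{-1}e^{\kappa\ell}>3$. Given $x$, let $y\in W^{uu}(x;R)$ be the point provided by that definition, and set
\[
B=f^{-m}\big(W^{uu}(f^my;R+2)\big).
\]
For $y'\in B$ and $0\leq j\leq m$ we have $d(f^jy',f^jy)\leq C'\nu^{m-j}$, with uniform constants $C'$ and $\nu<1$. Cut this piece of the orbit of $y'$ into blocks of length $\ell$ and a remainder. By uniform continuity, $\con(\bD f^\ell)>2$ on every block, except for a number of final blocks that is bounded independently of $m$ and $x$. The conorm is supermultiplicative. Hence, for large $m$, we have $\con(\bD f^m)>3$ on $B$. We also take $m$ so large that $f^{-m}$ contracts the strong unstable leaves by a factor less than $1/(8R+8)$.

Let $h$ be close to $f^m$. By continuity of the strong unstable discs, $W^{uu}_h(x;R+\frac12)$ contains a point $y_h$ close to $y$, and the set
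\[
B_h=h^{-1}\big(W^{uu}_h(hy_h;R+1)\big)
\]
lies in a small neighborhood of $B$. Both statements are uniform in $x$. Thus $B_h\subset G_m$. The intrinsic diameter of $B_h$ is less than $1/2$, so $B_h\subset W^{uu}_h(x;R+1)$.

We have shown that every strong unstable disc of $h$ of radius $R+1$ contains a compact subset of $G_m$ that $h$ maps onto another such disc. A nested intersection gives, in every such disc, a point whose forward orbit stays in $G_m$. Finally, some forward iterate of $U$ contains one of these discs.
\end{proof}

If an iterate of a diffeomorphism is mixing, so is the diffeomorphism. It is therefore enough to prove that some $f^m$ is robustly mixing. Choose $m$ such that Lemma~\ref{l.good} applies and
\[
f^m(P)=P\subset G_m,\qquad \|Df^m|_{E^{ss}}\|\leq1,\qquad \con(Df^m|_{E^{uu}})\geq2 .
\]
We require the corresponding properties for $f^{-m}$ and $Q$ as well. From now on we write $f$ for $f^m$. Put
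\[
K=\{x:\ \con(\bD f(x))\geq2\},\qquad \Lambda^+=\bigcap_{j\in\Z}f^j(K).
\]
Define $\Lambda^-$ in the same way using $f^{-1}$. Then $P\subset\Lambda^+$ and $Q\subset\Lambda^-$, and $P$ lies in the interior of $K$.

\medskip\noindent\textbf{Growing discs.}
Choose a continuous complement of $\cO$ in $E^c$, with the norm of $E^c/\cO$, and let $Y$ be its sum with $E^{uu}$. Then $TM=Z\oplus Y$, and $Z$ is invariant. We use maximum norms on all these direct sums. At a point of $K$,
\begin{equation}\label{eq.block}
Df(z,y)=(A_1z+A_2y,\ A_3y),\qquad \|A_1\|\leq1,\quad \|A_2\|\leq\tfrac1{100},\quad \con(A_3)\geq2 .
\end{equation}
The bound on $A_2$ is obtained by multiplying the norm of $Z$ by a small constant.

Let $\exp$ be the exponential map of a smooth metric. There are $r>0$ and a $C^1$ neighborhood of $f$ with the following property. For $h$ in this neighborhood and $x\in K$, the map $\exp_{h(x)}^{-1}\circ h\circ\exp_x$ has the following form on the ball of radius $r$:
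\[
(z,y)\mapsto(A_1'z,\ A_3'y)+e(z,y),\qquad
\|A_1'\|\leq1.1,\quad \con(A_3')\geq1.9,\quad e(0)=0,\quad \mathrm{Lip}(e)\leq0.1 .
\]
Let $(z,y)$ be the difference of two points of that ball, and let $(z',y')$ be the difference of their images. Then
\begin{equation}\label{eq.cone}
|z'|\leq1.2\max\{|z|,|y|\},\qquad\text{and}\qquad |y'|\geq1.8\,|y|\ \text{ if }\ |z|\leq|y| .
\end{equation}

For $0<\rho\leq r$, a \emph{$\rho$-graph at $x$} is the image under $\exp_x$ of the graph of a $1$-Lipschitz map from the closed $\rho$-ball of $Y_x$ to $Z_x$ that sends $0$ to $0$. The estimates above and the Lipschitz inverse function theorem give the usual graph transform:
\begin{itemize}
\item[($*$)] If $D$ is a $\rho$-graph at $x\in K$, then $h(D)$ contains a $\min\{r,1.8\rho\}$-graph at $h(x)$. On this new graph, $h^{-1}$ divides the norm of each point, read in the charts, by at least $1.8$.
\end{itemize}

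For $x\in\Lambda^+$, the local manifold $W^+_\loc(x)$ is an $r$-graph at $x$ all of whose points $u$ satisfy
\begin{equation}\label{eq.back}
\big|\exp^{-1}_{f^{-j}x}(f^{-j}u)\big|\leq r\,(1.8)^{-j}\qquad\text{for all }j\geq0 .
\end{equation}
It is the only such graph. Indeed, suppose that two distinct points satisfy \eqref{eq.back} and have the same $Y$-coordinate. By \eqref{eq.cone}, their difference has $|z|>|y|$ at all negative times, and it shrinks by a factor at most $1.2$ at each backward step. This contradicts \eqref{eq.back}. Recall also that every compact subset of the manifold $W^+(x)$ lies in $f^\ell(W^+_\loc(f^{-\ell}x))$ for large $\ell$.

We need two topological notions. A \emph{leaf} will mean one of the manifolds $W^\pm(x)$ with $x\in\Lambda^\pm$, with its manifold topology. A \emph{disc in $X$} is a continuous map from a closed Euclidean ball to $X$.
\begin{itemize}
\item A sequence $X_i$ of sets or leaves \emph{approximates} a leaf $X$ if every disc in $X$ is a uniform limit of discs in $X_i$.
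\item Two leaves $X,X'$ \emph{cross} if there are discs $\sigma$ in $X$ and $\sigma'$ in $X'$ such that any two discs in $M$ sufficiently close to $\sigma$ and $\sigma'$, in the uniform distance, have intersecting images.
\end{itemize}
Leaves with a point of transverse intersection cross, by Brouwer's fixed point theorem. If $X$ crosses $X'$, and $X_i,X_i'$ approximate $X,X'$, then $X_i$ meets $X_i'$ for large $i$. If $X_i$ and $X_i'$ are leaves, they also cross for large $i$.

\begin{lemma}\label{l.limit}
Let $h_i\to f$ in the $C^1$ topology. Let $z_i$ be a point whose forward $h_i$-orbit lies in $K$, and let $D_i$ be a $\rho_i$-graph at $z_i$. Suppose that
\[
n_i\to\infty,\qquad (1.8)^{n_i}\rho_i\to\infty,\qquad h_i^{n_i}(z_i)\to x .
\]
Then $x\in\Lambda^+$, and the sets $h_i^{n_i}(D_i)$ approximate $W^+(x)$.
\end{lemma}

\begin{proof}
For each $j\in\Z$, the point $f^j(x)$ is the limit of the points $h_i^{n_i+j}(z_i)\in K$. Hence $x\in\Lambda^+$.

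Fix $\ell\geq0$. By ($*$), for large $i$ the set $h_i^{n_i-\ell}(D_i)$ contains an $r$-graph at $h_i^{n_i-\ell}(z_i)$. The points of this graph satisfy the analogue of \eqref{eq.back} for $h_i$, for $0\leq j\leq n_i-\ell$. By the Arzel\`a--Ascoli theorem, every subsequence of these graphs has a uniformly convergent subsequence. Any limit is an $r$-graph at $f^{-\ell}x$ that satisfies \eqref{eq.back}, so it equals $W^+_\loc(f^{-\ell}x)$. Thus the whole sequence converges to $W^+_\loc(f^{-\ell}x)$.

Applying $h_i^\ell$, we see that every disc in $f^\ell(W^+_\loc(f^{-\ell}x))$ is a uniform limit of discs in $h_i^{n_i}(D_i)$. Since $\ell$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{p.cross}
For all $x\in\Lambda^+$ and $x'\in\Lambda^-$, the leaves $W^+(x)$ and $W^-(x')$ cross.
\end{proposition}

\begin{proof}
We claim that the constant sequence $W^+(x)$ approximates $W^+(a)$ for some $a\in P$. By symmetry, $W^-(x')$ then approximates $W^-(b)$ for some $b\in Q$, and the proposition follows from (H3).

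Choose $j_i\to\infty$ such that $f^{-j_i}x$ converges to a point $x_\infty\in\Lambda^+$. The disc $W^+_\loc(x_\infty)$ is transverse to the plaque $\Pi(x_\infty)$ and has complementary dimension. Since $W^s(P)$ is dense, it contains a nearby plaque $\Pi$ that meets $W^+_\loc(x_\infty)$ transversally at an interior point $u$. For large $i$, the disc $W^+_\loc(f^{-j_i}x)$ meets $\Pi$ at a point $u_i$, with $u_i\to u$.

The iterates $f^n(\Pi)$ approach $P$ uniformly, so they lie in $K$ for all large $n$. The tangent space of $W^+_\loc(x_\infty)$ at $u$ is a complement of $Z$. Its iterates are therefore graphs of linear maps from $Y$ to $Z$. By \eqref{eq.block}, at points of $K$ a graph of slope $\beta$ is sent to a graph of slope at most $(\beta+\frac1{100})/2$. So we can fix $n_0$ such that the slope at $f^{n_0}u$ is less than $1/2$, and such that $f^n(\Pi)\subset K$ for all $n\geq n_0$.

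The local leaves vary continuously in the $C^1$ topology. Hence there is $\rho>0$ such that, for large $i$, the disc $f^{n_0}(W^+_\loc(f^{-j_i}x))$ contains a $\rho$-graph $D_i$ at $z_i=f^{n_0}u_i$. Put $n_i=j_i-n_0$. Along a subsequence, $f^{n_i}(z_i)$ converges to a point $a\in P$. Lemma~\ref{l.limit}, with $h_i=f$, shows that the discs $f^{n_i}(D_i)$ approximate $W^+(a)$. These discs are contained in $W^+(x)$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
Suppose that $h_i\to f$ and that no $h_i$ is mixing. Choose non-empty open sets $U_i,V_i$ such that
\begin{equation}\label{eq.miss}
h_i^n(U_i)\cap V_i=\emptyset
\end{equation}
for infinitely many $n\geq0$. By Lemma~\ref{l.good}, for large $i$ some iterate $h_i^{k_i}(U_i)$ contains a point $z_i$ whose forward orbit lies in $K$. This iterate is open, so it contains a $\rho_i$-graph at $z_i$ for some $\rho_i>0$. In the same way, $h_i^{-k_i'}(V_i)$ contains a $\rho_i'$-graph for the inverse map, at a point $z_i'$ with a good backward orbit.

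For each $i$, take an $n$ that satisfies \eqref{eq.miss} and is large enough to be written as
\[
n=k_i+n_i+n_i'+k_i',\qquad n_i,\,n_i'\geq i,\qquad (1.8)^{n_i}\rho_i\geq i,\qquad (1.8)^{n_i'}\rho_i'\geq i .
\]
Passing to a subsequence, we may assume that $h_i^{n_i}(z_i)\to x$ and $h_i^{-n_i'}(z_i')\to x'$. By Lemma~\ref{l.limit} and its version for the inverse, we have $x\in\Lambda^+$ and $x'\in\Lambda^-$, and the sets
\[
h_i^{k_i+n_i}(U_i)\qquad\text{and}\qquad h_i^{-k_i'-n_i'}(V_i)
\]
approximate $W^+(x)$ and $W^-(x')$ respectively. These leaves cross, by Proposition~\ref{p.cross}. So the two sets meet for large $i$, which contradicts \eqref{eq.miss}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition~\ref{p.base}, the base $g$ belongs to $\cS(N)$. Take $p$, $q$ and $J$ from Lemma~\ref{l.arc}. As explained in Section~\ref{ss.ext}, the extension $F=g_\varphi$ satisfies (H1) and (H2), with $P=\{p\}\times\T$ and $Q=\{q\}\times\T$.

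It remains to check (H3). Here $d\varphi=dt$, and $Dg$ preserves the orientation of $E^c$. So every term of the series \eqref{eq.dDelta} is positive when $dt(v)>0$, and every point of $J$ is regular. Since $g(J)=J$,
\[
\int_Jd\Delta=\sum_{j\in\Z}\int_{g^j(J)}dt=\sum_{j\in\Z}\int_Jdt=\infty .
\]
Thus $\Delta:J\to\T$ is onto, and (H3) follows from \eqref{eq.transv}. By Theorem~\ref{t.criterion}, $F$ is robustly mixing.

Now take $c$ as in Lemma~\ref{l.countable}. A periodic point of $F$ projects to a periodic point $x$ of $g$. If $x$ has period $n$, then $F^n$ acts on the circle over $x$ as the rotation by
\[
n\alpha+\sum_{j=0}^{n-1}t(g^jx).
\]
This number is rational for only countably many $\alpha$, and there are only countably many points $x$. So, for $\alpha$ outside a countable set, all these rotations are irrational and $F$ has no periodic point.
\end{proof}

\section{Other extensions: proofs of Theorems A and B}

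\begin{proof}[Proof of Theorem A]
Take $p$, $q$ and $\cJ$ from Lemma~\ref{l.pq}, and let $m$ be a common period of $p$ and $q$. Fix $z\in\cJ$. The orbit of $z$ accumulates only on the orbits of $p$ and $q$. A perturbation of $\varphi$ supported near $z$ therefore changes only the term $j=0$ of \eqref{eq.dDelta} at $z$. So $z$ is regular for a dense set of $\varphi$, and this condition is open. When it holds, $\Delta$ takes all values of some interval $I$ at regular points.

\smallskip\noindent\emph{Circle extensions.}
By a further small perturbation near $q$, we make $S_m\varphi(q)-S_m\varphi(p)$ irrational. The translates of $I$ by the positive multiples of this number cover $\T$. By \eqref{eq.shift}, every element of $\T$ is then the value of $\Delta$ at a regular point. This gives (H3), by \eqref{eq.transv}. Hypotheses (H1) and (H2) were checked in Section~\ref{ss.ext}. So $g_\varphi$ is robustly mixing for a dense set of $\varphi$, and robust mixing is an open condition.

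\smallskip\noindent\emph{Suspension flows.}
The suspension manifold is the quotient of $N\times\R$ by the extension
\[
g_{-\tau}(x,\theta)=(g(x),\theta-\tau(x)),
\]
and $X^t$ is induced by the translation $\theta\mapsto\theta+t$. We may assume $t>0$. We apply Theorem~\ref{t.criterion} with $\Gamma=\R$ acting by the flow.

The invariant bundles and strong leaves of $g_{-\tau}$ are preserved by the translations, so they descend to the quotient. In a bounded fundamental domain, $X^{nt}$ is a translation composed with $g_{-\tau}^{\,j}$, where $j$ is the number of returns to the base. For large $n$, the ratio $j/n$ is bounded above and below by positive constants. It follows that $X^t$ is partially hyperbolic, and that $\bD X^{nt}$ is $Dg^j|_{E^c}$ up to bounded factors. Thus (H1) is inherited from $g$. Hypothesis (H2) holds with $P$ and $Q$ the closed orbits over $p$ and $q$.

The manifolds $W^+(p,\theta)$ and $W^-(q,\theta')$ are the projections of the graphs described in Section~\ref{ss.ext}, for $\varphi=-\tau$. Put $T_p=S_m\tau(p)$ and $T_q=S_m\tau(q)$. In the quotient we may change $\theta$ by multiples of $T_p$, and $\theta'$ by multiples of $T_q$. By \eqref{eq.transv}, hypothesis (H3) therefore holds as soon as
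\[
I+T_p\Z+T_q\Z=\R .
\]
For a dense set of $\tau$, the point $z$ is regular and $T_p/T_q$ is irrational. In that case choose a smaller open interval $I'$ with closure in the interior of $I$. Finitely many of its translates by $T_q\Z$ cover $\R/T_p\Z$. This covering persists under small perturbations of $\tau$. So does the fact that all values in $I'$ are taken at regular points. Hence (H3) holds on an open and dense set of roof functions, and this set does not depend on $t$.

\smallskip\noindent\emph{Periodic points.}
For a periodic point $x$ of $g$ of period $n$, the sum $S_n\varphi(x)$ is irrational for a residual set of $\varphi$. If there are countably many such $x$, then $g_\varphi$ has no periodic point for a residual set of $\varphi$. The map $X^t$ has a periodic point only if $t$ is a rational multiple of the period of a closed orbit. This excludes countably many $t$.
\end{proof}

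\begin{proof}[Proof of Theorem B]
Let $g_0$ be the map of Section~\ref{ss.example} on $\T^3$, with $c$ as in Lemma~\ref{l.countable}, and let $p_0,q_0,J$ be given by Lemma~\ref{l.arc}. Let $g$ be the product of $n$ copies of $g_0$. The center rates of $g_0$ are uniformly close to $1$, so $g$ is partially hyperbolic, and its strong leaves are products of strong leaves. Hence $g\in\cS(\T^{3n})$, and $g$ has countably many periodic points. Put $p=(p_0,\dots,p_0)$ and $q=(q_0,\dots,q_0)$. Then $J^n$ is a smooth $n$-dimensional submanifold contained in $W^u(p)\cap W^s(q)$.

Choose a small cube $I\subset J^n$ and an open neighborhood $W$ of $I$ in $\T^{3n}$, such that $W$ avoids $p$, $q$ and all the sets $g^j(I)$ with $j\neq0$. Cover $\Gamma$ by the interiors of finitely many embedded closed balls. Choose as many disjoint closed balls inside $I$, and map them diffeomorphically onto the balls of the cover. Since $\Gamma$ is connected, this map extends to a smooth map $\varphi:\T^{3n}\to\Gamma$ that equals the identity element outside $W$. Every element of $\Gamma$ is the value of $\varphi|_I$ at a point where $\varphi|_I$ is a local diffeomorphism.

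For $z\in I$, the function $\varphi$ is trivial at all other points of the orbit of $z$. Therefore the point of $W^+(p,\gamma)$ over $z$ is $(z,\gamma)$, and the point of $W^-(q,\gamma')$ over $z$ is $(z,\varphi(z)^{-1}\gamma')$. These points coincide when $\varphi(z)=\gamma'\gamma^{-1}$. The intersection is transverse if $\varphi|_I$ is a local diffeomorphism at $z$. So (H3) holds, and $g_\varphi$ is robustly mixing by Theorem~\ref{t.criterion}.

Robust mixing survives small perturbations of $\varphi$. For each $\ell\geq1$, the set $\{\gamma:\gamma^\ell=e\}$ is a proper analytic subset of $\Gamma$, so it is closed and nowhere dense. By Baire's theorem, we can perturb $\varphi$ so that its product along every periodic orbit of $g$ has infinite order. Then $g_\varphi$ has no periodic point. It preserves the product of Lebesgue and Haar measures, and it commutes with right translations. It acts isometrically on the fibers, which gives $n$ zero Lyapunov exponents for every invariant measure.
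\end{proof}

\end{document}
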